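\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZT}{\mathbb{Z}/2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\we}{\wedge}
\newcommand{\Lam}{\Lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\fsl}{\mathfrak{sl}}
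\newcommand{\ME}{\mathcal{E}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\MR}{\mathcal{R}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\MV}{\mathcal{V}}
\newcommand{\MX}{\mathcal{X}}
\newcommand{\MY}{\mathcal{Y}}
\newcommand{\bv}{\mathbf{v}}

\begin{document}

\title[The Kapustin--Witten equations for generic metrics]{The Kapustin--Witten equations for generic metrics and the deformation problem for $\ZT$ harmonic 1-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generic metrics theorem for the unperturbed Kapustin--Witten equations with structure group $\SU(2)$ or $\SO(3)$ on a closed four-manifold. Non-flat solutions are never cut out transversely. For a generic metric, however, those whose Higgs field lies in no proper parallel subbundle form a smooth manifold of dimension $1-3\chi$.

As applications, we show that for a generic metric on a four-manifold with $b_1=0$ every solution is flat or an instanton. In the simply connected case every Higgs field vanishes, so the divergence described by Taubes does not occur. We also show that, for these metrics, a $\ZT$ harmonic 1-form is a limit of solutions only if it is a limit of flat connections, in contrast with He's theorem for K\"ahler metrics.
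\end{abstract}

\maketitle

\section{Introduction}

The behavior of sequences of solutions to the Kapustin--Witten equations \cite{KW} was determined by Taubes \cite{Taubes} for the groups $\SU(2)$ and $\SO(3)$. On a closed four-manifold, after passing to a subsequence, either the Higgs fields stay bounded and there is an Uhlenbeck limit, or they diverge and their renormalizations converge to a $\ZT$ harmonic 1-form. The second alternative is the main obstacle to using these equations as one uses instantons, and one would like to know when it occurs. On a K\"ahler surface the equations reduce to the Hitchin--Simpson equations \cite{Tanaka}, and He \cite{He} proved that every $\ZT$ harmonic 1-form is then a limit of solutions. Much less is known for other metrics. Huang \cite{Huang1,Huang2} proved gap theorems that separate the instantons from the remaining solutions, the index is computed in \cite{MW}, and transversality for related equations has been obtained with the help of additional perturbation terms \cite{Feehan,Guan}.

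This paper describes the moduli space for a generic metric, without perturbing the equations, as Freed and Uhlenbeck \cite{FU} did for instantons. The outcome is the opposite of the K\"ahler picture.

Let $(X,g)$ be a closed, connected, oriented Riemannian four-manifold with Euler characteristic $\chi$ and signature $\sigma$. Let $E$ be an oriented Euclidean bundle of rank three, with the cross product as Lie bracket. The case of $\SU(2)$ is included by passing to the adjoint bundle. For a metric connection $A$ on $E$ and a Higgs field $\phi\in\Omega^1(E)$, we write the curvature of the complex connection $A+i\phi$ as $F+iG$, so that
\[
F:=F_A-\tfrac12[\phi\we\phi],\qquad G:=d_A\phi .
\]
The Kapustin--Witten equations are
\begin{equation}\label{eq_KW}
F^+=0,\qquad G^-=0,\qquad d_A^*\phi=0 .
\end{equation}
There are no solutions when $p_1(E)>0$. When $p_1(E)=0$ every solution is \emph{flat}, meaning $F=G=0$, and when $p_1(E)<0$ no solution is flat.

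Let $W\subset E$ be the smallest $A$-parallel subbundle with $\phi\in\Omega^1(W)$. We call a solution an \emph{instanton}, \emph{abelian}, \emph{real} or \emph{full} according as $W$ has rank $0$, $1$, $2$ or $3$. Instantons are the pairs $(A,0)$ with $A$ anti-self-dual. For a real solution, $A+i\phi$ reduces to the real form $\mathrm{PGL}_2(\R)$ of $\PSL_2(\C)$.

Compared with instantons, two difficulties arise. First, the linearization of \eqref{eq_KW} at a non-flat solution is never surjective, since $(G,-F,0)$ always lies in its cokernel. Second, the first variation of the metric imposes only ten linear conditions at each point on a cokernel element, which has $21$ components. The rank argument of \cite{FU} therefore does not apply.

\subsection{Main Result}
The first of these obstructions turns out to be the only one for a generic metric, and it raises the dimension of the moduli space by one.

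\begin{theorem}\label{thm_main}
There is a residual set $\MR$ of smooth metrics on $X$ such that the following holds for every $g\in\MR$ and every $E$ with $p_1(E)<0$.
\begin{itemize}
\item[(i)] At each full solution, the cokernel of the linearized equations is spanned by $(G,-F,0)$. The gauge equivalence classes of full solutions form a smooth manifold of dimension $1-3\chi$.
\item[(ii)] Each real solution is cut out transversely among real configurations. The gauge equivalence classes of real solutions form a smooth manifold of dimension $2p_1(E)-\frac12(3\chi-\sigma)$.
\item[(iii)] If $\chi+\sigma>0$, there are no abelian solutions.
\end{itemize}
A manifold of negative dimension is understood to be empty.
\end{theorem}

The proof starts from the Freed--Uhlenbeck identity and varies the metric again. If an extra cokernel element survives for a non-meager set of metrics, then the response of all the fields to a change of metric is a pseudodifferential operator of order zero, up to finite rank. Its symbols generate a Lie algebra that contains
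\[
\fsl(\Lam^1)\oplus\fsl(\Lam^+)\oplus\fsl(\Lam^-).
\]
Any persistent pointwise relation among the fields is therefore preserved when 1-forms, self-dual 2-forms and anti-self-dual 2-forms are transformed \emph{independently}. This symmetry is much larger than $\SO(4)$, and it reduces the theorem to linear algebra.

The device of differentiating a persistent degeneracy, and then using the fact that an operator of finite rank has zero symbol, is modelled on Henry's work on perturbations of the boundary \cite{Henry}. Symbols of second variations of the metric are also used, for a different problem, in \cite{CKL}.

\subsection{Applications}
We give two applications, one to compactness and one to the deformation problem.

\subsubsection{Compactness for generic metrics}
The numerical hypothesis in the next theorem holds whenever $b_1(X)=0$. It also holds for hyperbolic four-manifolds and for minimal surfaces of general type.

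\begin{theorem}\label{thm_vanishing}
Suppose $-\chi<\sigma\le 3\chi$ and $g\in\MR$. Then every solution to \eqref{eq_KW}, on every bundle, is flat or an instanton.

In particular, suppose that $X$ is simply connected, or more generally that every homomorphism $\pi_1(X)\to\PSL_2(\C)$ has finite image. Then for $g\in\MR$ every solution has $\phi=0$.
\end{theorem}

Thus, for a generic metric on a simply connected four-manifold, the Kapustin--Witten moduli spaces are exactly the instanton moduli spaces, and their only ends are those of Uhlenbeck.

\subsubsection{The deformation problem}
We use the definition in \cite{He}. A $\ZT$ harmonic 1-form is a nowhere vanishing two-valued harmonic 1-form $\bv=\pm v$, defined off a proper closed subset of $X$, with $\bv$ and $\nabla\bv$ square integrable. We say that $\bv$ is a \emph{limit} of solutions $(A_i,\phi_i)$, on bundles that may depend on $i$, if $r_i:=\|\phi_i\|_{L^2}\to\infty$ and $r_i^{-2}\la\phi_i\otimes\phi_i\ra$ converges weakly to a positive multiple of $\bv\otimes\bv$.

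\begin{question}[Deformation problem, cf.\ \cite{He}]
Which $\ZT$ harmonic 1-forms on a closed four-manifold are limits of solutions to the Kapustin--Witten equations?
\end{question}

For a K\"ahler metric, all of them are \cite[Theorem 1.3]{He}. This includes a form on a simply connected surface of Bogomolov and de Oliveira \cite{BO}, which cannot be a limit of flat connections \cite[Corollary 1.4]{He}. That example shows that Theorem \ref{thm_vanishing} does not hold for all metrics. For generic metrics the answer is different.

\begin{theorem}\label{thm_deformation}
Suppose $-\chi<\sigma\le3\chi$ and $g\in\MR$. A $\ZT$ harmonic 1-form on $(X,g)$ is a limit of solutions to \eqref{eq_KW} if and only if it is a limit of flat solutions.
\end{theorem}

In dimension three, He, Wentworth and Zhang \cite{HWZ} used harmonic maps to trees to produce $\ZT$ harmonic 1-forms that are not limits of flat connections. In dimension four one must also exclude solutions of every instanton number, and Theorem \ref{thm_deformation} does this.

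\begin{corollary}\label{cor_example}
Let $\pi_1(X)$ be the free product of two copies of the alternating group $A_6$. Then every metric on $X$ carries a $\ZT$ harmonic 1-form. For $g\in\MR$, none of these forms is a limit of solutions to \eqref{eq_KW}.
\end{corollary}

We make no claim for structure groups of higher rank. When $\chi\le0$, Theorem \ref{thm_main} gives smoothness but does not settle the deformation problem.

\medskip
\textbf{Conventions.} For $E$-valued forms, $[\alpha\we\alpha']$ and $\la\alpha\we\alpha'\ra$ combine the wedge product with the bracket and with the metric of $E$. The \emph{span} of an $E$-valued form at a point is the subspace of $E$ spanned by its values, and its \emph{rank} is the dimension of the span. We write $\Phi$ for the span of $\phi$. An element $\theta\in\Lam^\pm\otimes E$ is also viewed as a linear map $\omega\mapsto\theta(\omega)$ from $\Lam^\pm$ to $E$.

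\section{The Kapustin--Witten Equations and Their Linearization}
In this section, we collect the identities satisfied by solutions and describe the obstruction space.

\subsection{Basic Identities}
For a real 2-form $\theta$, define the skew endomorphism $\hat\theta$ of $\Lam^1$ by $*\hat\theta\alpha=\theta\we\alpha$. We can identify $\Lam^1$ with the quaternions so that $\Lam^+$ acts by left multiplication, and $\Lam^-$ by right multiplication, by imaginary quaternions. In particular, $\theta\we\alpha\ne0$ whenever $\theta\in\Lam^\pm$ and $\alpha\in\Lam^1$ are both nonzero.

\begin{lemma}\label{lem_identities}
Every pair $(A,\phi)$ satisfies
\begin{gather}
d_AF=[\phi\we G],\qquad d_AG=-[\phi\we F],\label{eq_Bianchi}\\
\int_X\la F\we F\ra-\la G\we G\ra=4\pi^2p_1(E),\qquad \int_X\la F\we G\ra=0.\label{eq_CW}
\end{gather}
Hence a solution has $\|F\|_{L^2}^2+\|G\|_{L^2}^2=-4\pi^2p_1(E)$.
\end{lemma}

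\begin{proof}
Take real and imaginary parts in the Bianchi identity and the Chern--Weil formula for $A+i\phi$.
\end{proof}

\begin{lemma}\label{lem_rankone}
If the Higgs field of a solution has rank one on an open set, then its span is parallel there.
\end{lemma}

\begin{proof}
Locally $\phi=v\otimes u$ with $|u|=1$ and $v\neq0$. For a section $e\perp u$, put $\nu=\la\nabla_Au,e\ra$. The form $\la G,e\ra=-v\we\nu$ is self-dual and decomposable, so it vanishes. Also $0=\la d_A^*\phi,e\ra=-\la v,\nu\ra$. Therefore $\nu=0$.
\end{proof}

\subsection{The Obstruction Space}
Let $\ME(A,\phi)=(F^+,G^-,d_A^*\phi)$. At a solution, let $H^2$ be the $L^2$-orthogonal complement of the image of the linearization of $\ME$. We write its elements as
\[
\beta=(B,C,\xi)\in\Omega^+(E)\oplus\Omega^-(E)\oplus\Omega^0(E),\qquad \psi:=d_A\xi .
\]
We have
\begin{equation}\label{eq_pairing}
\la\beta,\ME\ra_{L^2}=\int_X\la B\we F\ra-\la C\we G\ra+\la d_A\xi\we*\phi\ra .
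\end{equation}
Varying $A$ and $\phi$ and integrating by parts, we find that $\beta\in H^2$ if and only if
\begin{equation}\label{eq_adjoint}
d_AB=[\phi\we C]+*[\phi,\xi],\qquad d_AC=-[\phi\we B]+*\psi .
\end{equation}
This system has injective symbol. By \eqref{eq_Bianchi}, it has the solution
\[
\beta_0:=(G,-F,0).
\]

For a real solution we put $L=W$ and $\ell=W^\perp$. A pair is a \emph{real configuration} for the splitting $E=\ell\oplus L$ if $A$ preserves the splitting and $\phi\in\Omega^1(L)$. Then $F\in\Omega^2(\ell)$ and $G\in\Omega^2(L)$. The obstruction space among real configurations is
\[
H^2_\R:=H^2\cap\big(\Omega^+(\ell)\oplus\Omega^-(L)\oplus\Omega^0(L)\big).
\]

On 1-forms with values in a Euclidean bundle $U$ of rank $r$, the operator $d_A^*+d_A^\pm$ has index $\mp2p_1(U)-\frac r2(\chi\pm\sigma)$. The linearized equations with gauge fixing therefore have index
\begin{equation}\label{eq_index}
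-3\chi \quad\text{in general},\qquad 2p_1(E)-\tfrac12(3\chi-\sigma)\quad\text{among real configurations}.
\end{equation}

\begin{definition}
Let $p_1(E)<0$. An \emph{excess obstruction} is an element of $H^2\setminus\R\beta_0$ at a full solution, or an element of $H^2_\R\setminus\{0\}$ at a real solution.
\end{definition}

\subsection{Analytic Metrics}
By Whitney's embedding theorem, we may assume that $X$ is a real analytic submanifold of an open cube $(-1,1)^n$. Let $\MH$ be the separable Banach space of symmetric 2-tensors on the cube whose components are power series with absolutely summable coefficients. Restriction to $X$ is continuous and has dense image in the smooth symmetric 2-tensors. Let $\MP\subset\MH$ be the open set of tensors that are positive definite on $X$. We denote an element of $\MH$ and its restriction by the same letter. Metrics in $\MP$ are real analytic, which gives unique continuation in the following form.

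\begin{lemma}\label{lem_analytic}
Let $g\in\MP$, let $(A,\phi)$ be a solution, and let $U\subset X$ be open and non-empty.
\begin{itemize}
\item[(i)] An element of $H^2$ that vanishes on $U$ is zero. In particular, a non-flat solution is not flat on $U$.
\item[(ii)] If $\phi|_U$ takes values in a parallel subbundle of $E|_U$ of rank $r$, then $\rank W\le r$.
\end{itemize}
\end{lemma}

\begin{proof}
In a local Coulomb gauge \cite{Uhlenbeck}, the equations form an elliptic system with analytic coefficients. So $A$ and $\phi$ are analytic \cite{Morrey}, and so are the solutions of \eqref{eq_adjoint}. This proves (i), where the last assertion is the case $\beta=\beta_0$.

For (ii), let $W_x\subset E_x$ be spanned by the values of all the tensors $\nabla_A^j\phi$, $j\ge0$, at $x$. Take an analytic path from $x$ and a parallel section $e$ along it that is orthogonal to $W_x$ at $x$. The components of $\la\nabla_A^j\phi,e\ra$ in a parallel frame are analytic and vanish to infinite order at $x$, so they vanish identically. Hence the spaces $W_x$ form a parallel subbundle, which must be $W$. For $x\in U$ we have $\dim W_x\le r$.
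\end{proof}

\section{Obstructions That Persist Under Variation of the Metric}
Most of the paper is devoted to the following statement.

\begin{theorem}\label{thm_meager}
The set of $g\in\MP$ for which some solution has an excess obstruction is meager in $\MP$.
\end{theorem}

In this section, we assume that it fails, and we construct a set of solutions with excess obstructions that can be differentiated in every direction of the metric. The contradiction is reached in Section \ref{sec_vanishing}.

\subsection{A Form of the Sard--Smale Theorem}

\begin{lemma}\label{lem_Sard}
Let $\pi:N\to\MP$ be a smooth Fredholm map from a second countable Banach manifold, and let $Z\subset N$ be a subset with $\pi(Z)$ non-meager. Then there are a submanifold $N'\subset N$ of finite codimension and a non-empty set $S\subset Z\cap N'$ such that, for every $s\in S$:
\begin{itemize}
\item[(i)] $d\pi:T_sN'\to\MH$ is surjective;
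\item[(ii)] if a smooth function defined near $s$ in $N'$ vanishes on a neighborhood of $s$ in $S$, then its differential at $s$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the connected submanifolds $N'$ of finite codimension for which $\pi(Z\cap N')$ is non-meager. Some component of $N$ is one of them. The critical values of $\pi|_{N'}$ form a meager set \cite{Smale}, so the index of $\pi|_{N'}$ is non-negative. Choose $N'$ with the least index, and let $Z'\subset Z\cap N'$ be the set of regular points of $\pi|_{N'}$. Then $\pi(Z')$ is non-meager.

Let $S$ be obtained from $Z'$ by removing every relatively open subset with meager image. By second countability, the removed set has meager image. So $S$ is non-empty, and each of its non-empty relatively open subsets has non-meager image. Property (i) is clear. If (ii) failed for a function $f$, then a neighborhood of $s$ in $f^{-1}(0)$ would be an admissible submanifold of smaller index.
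\end{proof}

\subsection{The Set of Persistent Obstructions}\label{subsec_S}
We fix a reference metric. By the slice theorem \cite[Section 4.2]{DK} and second countability, there are countably many smooth connections $A_0$ on $E$ such that every connection is gauge equivalent to one satisfying
\begin{equation}\label{eq_slice}
d_{A_0}^*(A-A_0)=0
\end{equation}
for one of them. Here the adjoint is taken in the reference metric. The same holds for connections and gauge transformations that preserve a splitting $E=\ell\oplus L$. There are countably many bundles and splittings up to isomorphism. Since Theorem \ref{thm_meager} is assumed to fail, we may fix $E$, $A_0$, the type of solution (full or real), and in the real case the splitting, so that excess obstructions still occur for a non-meager set of metrics. In the real case we use only real configurations and triples $\beta\in\Omega^+(\ell)\oplus\Omega^-(L)\oplus\Omega^0(L)$.

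Let $u=(A,\phi,\beta)$ be of class $L^2_k$ with $k\ge10$. We identify the bundles $\Lam^\pm$ of different metrics by the positive symmetric isometries from the reference metric. The equations \eqref{eq_KW}, \eqref{eq_adjoint} and \eqref{eq_slice} then form a smooth equation
\[
\MT(g,u)=0,\qquad g\in\MP,
\]
whose solutions are smooth by elliptic regularity. At a solution, $D_u\MT$ is a first-order differential operator with injective symbol. So it has finite-dimensional kernel and closed range. Composing $\MT$ with the orthogonal projection onto this range and applying the implicit function theorem, we see that $\MT^{-1}(0)$ is locally contained in a Banach manifold $N$ whose projection to $\MP$ is Fredholm.

Countably many such manifolds cover $\MT^{-1}(0)$. Lemma \ref{lem_Sard} applies to one of them, with $Z$ the set of zeros of $\MT$ at which the solution has the chosen type and $\beta$ is an excess obstruction. We fix the resulting $S\subset N'$ until the end of Section \ref{sec_vanishing}.

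For each $s\in S$, choose a linear right inverse
\[
h\longmapsto(h,\dot u)\in T_sN',\qquad h\in\MH,
\]
of $d\pi$. Dots will denote derivatives in these directions. By Lemma \ref{lem_Sard}(ii), \emph{every smooth relation that holds on $S$ near $s$ may be differentiated in these directions}. This includes relations with values in a Sobolev space, as one sees by applying linear functionals. In particular,
\begin{equation}\label{eq_linearized}
D_u\MT\,\dot u=-D_g\MT\,h .
\end{equation}

We let a symmetric tensor $h$ act on forms as a derivation, written $\theta\mapsto h\cdot\theta$. The variation of the Hodge star is
\begin{equation}\label{eq_star}
\dot*\,\theta=*\big(\tfrac12(\tr h)\theta-h\cdot\theta\big).
\end{equation}
On 2-forms, $h\cdot\theta=h_0\cdot\theta+\frac12(\tr h)\theta$, where $h_0$ is the trace-free part of $h$. The operator $h_0\cdot$ is self-adjoint and exchanges $\Lam^+$ with $\Lam^-$, and it gives an isomorphism $\Sym^2_0\Lam^1\cong\operatorname{Hom}(\Lam^-,\Lam^+)$.

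\begin{lemma}\label{lem_stress}
For every $s\in S$ and every symmetric tensor $h$, we have pointwise
\begin{equation}\label{eq_stress}
\la B,h\cdot F\ra+\la C,h\cdot G\ra+\la\psi,\,2h\cdot\phi-(\tr h)\phi\ra=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq_linearized}, for $h\in\MH$ the variation of $\ME$ with respect to the metric lies in the image of the linearization of $\ME$. It is therefore orthogonal to $\beta$:
\[
\int_X\big(\tfrac12\la B,\dot*F\ra-\tfrac12\la C,\dot*G\ra\big)\,\mathrm{vol}+\int_X\la\psi\we\dot*\phi\ra=0 .
\]
By \eqref{eq_star}, the integrand is $-\frac12$ times the left side of \eqref{eq_stress}. The lemma follows because $\MH$ is dense.
\end{proof}

\section{The Symbol of a Variation and a Pointwise Symmetry}
In this section, we show that the pointwise relations that hold on $S$ have a large group of symmetries.

Let $\MX$ be the space of triples $(s,x,e)$, where $s\in S$, $x\in X$, and $e$ consists of oriented orthonormal frames of $E_x$ and of $T_xX$ for the metric of $s$. It is a principal bundle over $S\times X$. With $\Lam^1,\Lam^\pm$ now denoting the spaces of forms on $\R^4$, the components of the fields define a continuous map
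\[
\Psi=(\phi,\psi,G,B,F,C,\xi):\MX\to\MV,
\]
\[
\MV:=(\Lam^1\oplus\Lam^1\oplus\Lam^+\oplus\Lam^+\oplus\Lam^-\oplus\Lam^-\oplus\R)\otimes\R^3 .
\]
The group
\[
\Gamma:=\SL(\Lam^1)\times\SL(\Lam^+)\times\SL(\Lam^-)
\]
acts on $\MV$. Its first factor acts on $(\phi,\psi)$, its second on $(G,B)$, and its third on $(F,C)$.

\subsection{The Symbol}
For a unit covector $\zeta$, let $R_\zeta=1-2\zeta\we\iota_\zeta$ be the reflection in $\zeta^\perp$, acting on forms. For $h\in\Sym^2\Lam^1$, define
\begin{equation}\label{eq_M}
M(\zeta,h)\theta:=-\tfrac12R_\zeta(h\cdot\theta)-\tfrac14(\tr h)(1-R_\zeta)\theta .
\end{equation}
This vanishes on 0-forms. On 2-forms it equals
\begin{equation}\label{eq_M2}
M(\zeta,h)\theta=-\tfrac12R_\zeta(h_0\cdot\theta)-\tfrac14(\tr h)\theta ,
\end{equation}
and it preserves $\Lam^\pm$ because $R_\zeta$ and $h_0\cdot$ both exchange the two summands. So $M(\zeta,h)$ acts on $\MV$, and we regard it as a linear vector field.

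\begin{lemma}\label{lem_symbol}
Let $\Omega\subset\MX$ be open, and let $P$ be a smooth function on an open subset of $\MV$ containing $\Psi(\Omega)$. If $P$ vanishes on $\Psi(\Omega)$, then so does its derivative along $M(\zeta,h)$, for all $\zeta$ and $h$.
\end{lemma}

\begin{proof}
Fix $(s,x,e)\in\Omega$. We will use the following standard fact. A first-order operator $D$ with injective symbol on a closed manifold has a classical pseudodifferential operator $Q$ of order $-1$ such that $1-QD$ is the projection onto the finite-dimensional kernel of $D$. We write $\equiv$ for equality modulo a finite-dimensional space of smooth sections that does not depend on $h\in\MH$.

\textbf{Step 1: The variation of the connection.}
The operator $D_g\MT$ is a differential operator of order at most one in $h$. So \eqref{eq_linearized} gives $\dot A\equiv Q_0h$ for a classical pseudodifferential operator $Q_0$ of order zero.

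\textbf{Step 2: The variation of the fields.}
Let $\theta$ be any of $\phi,\psi,G,B,F,C,\xi$. On $S$, both $d_A\theta$ and $d_A{*\theta}$ are algebraic expressions in these seven fields and the metric. For $\phi$ and $\xi$ this follows from \eqref{eq_KW} and the definitions. For the 2-forms it follows from \eqref{eq_Bianchi}, \eqref{eq_adjoint} and $*\theta=\pm\theta$. For $\psi$ we have
\[
d_A\psi=[F_A,\xi],\qquad d_A{*\psi}=[F_A\we C]+[G\we B]-[\phi\we d_AB],
\]
where $F_A=F+\frac12[\phi\we\phi]$ and $d_AB$ is given by \eqref{eq_adjoint}.

Differentiating these relations, we obtain
\[
d_A\dot\theta=\cdots,\qquad d_A{*\dot\theta}=-d_A(\dot*\,\theta)+\cdots,
\]
where the omitted terms are algebraic and linear in $h$, $\dot A$ and the variations of the seven fields. As a system for those variations, this has injective symbol. By Step 1, $\dot\theta\equiv Q_\theta h$ for a classical operator $Q_\theta$ of order zero. At a unit covector $\zeta$, its principal symbol sends $h$ to the unique form $\vartheta$ with
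\[
\zeta\we\vartheta=0,\qquad \zeta\we(*\vartheta+\dot*\,\theta)=0 .
\]
By \eqref{eq_star}, $\vartheta=\frac12(1-R_\zeta)\big(h\cdot\theta-\frac12(\tr h)\theta\big)$.

\textbf{Step 3: Passing to frames.}
Extend $e$ to frames over a small neighborhood $U$ of $x$. For a metric $g'$ near the metric $g$ of $s$, apply $(g^{-1}g')^{-1/2}$ to the tangent frame to make it $g'$-orthonormal. The components of $\theta$ in this frame vary by $\dot\theta-\frac12h\cdot\theta$, and
\[
\vartheta-\tfrac12h\cdot\theta=M(\zeta,h)\theta .
\]
Using the components of $F^-$ and $G^+$, we extend $\Psi$ in these frames to a smooth map on a neighborhood of $s$ in $N'$. Then $\dot\Psi\equiv Qh$ over $U$, where $Q$ has order zero and principal symbol $h\mapsto M(\zeta,h)\Psi$.

If $U$ is small, then $P(\Psi)$ vanishes over $U$ for all points of $S$ near $s$. Hence $dP_\Psi(\dot\Psi)=0$ on $U$ for every $h\in\MH$. The operator $h\mapsto dP_\Psi(Qh)|_U$ thus has finite rank on $\MH$, and by density it has finite rank on all smooth $h$. After multiplication by a cutoff function it is compact on $L^2$. A compact classical operator of order zero has vanishing principal symbol, so $dP_\Psi(M(\zeta,h)\Psi)=0$ at $x$.
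\end{proof}

\subsection{The Symmetry}

\begin{lemma}\label{lem_Lie}
The Lie algebra $\mathfrak m$ generated by the operators $M(\zeta,h)$ contains the Lie algebra of $\Gamma$.
\end{lemma}

\begin{proof}
We regard $\mathfrak m$ as a subalgebra of $\mathfrak{gl}(\Lam^1)\oplus\mathfrak{gl}(\Lam^+)\oplus\mathfrak{gl}(\Lam^-)$. When $h$ is the identity, \eqref{eq_M} and \eqref{eq_M2} give $M(\zeta,h)=(\frac12R_\zeta-1,-1,-1)$. The differences of these elements, as $\zeta$ varies, span the trace-free symmetric endomorphisms of $\Lam^1$. These generate $\fsl(\Lam^1)$, so $\fsl(\Lam^1)\subset\mathfrak m$.

Now fix $\zeta$ and let $h$ be trace-free. By \eqref{eq_M2}, the component $K$ of $M(\zeta,h)$ on $\Lam^-$ is an arbitrary endomorphism, and the component on $\Lam^+$ is $K':=R_\zeta K^{\mathsf T}R_\zeta$. The map $K\mapsto K'$ reverses products. Therefore
\[
\big[(K_1',K_1),(K_2',K_2)\big]=\big(-[K_1,K_2]',\,[K_1,K_2]\big).
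\]
Adding and subtracting $([K_1,K_2]',[K_1,K_2])$, we see that the projection of $\mathfrak m$ to the last two factors contains $\fsl(\Lam^+)\oplus\fsl(\Lam^-)$. Since $\fsl(\Lam^1)\subset\mathfrak m$, each element of this sum has a lift to $\mathfrak m$ that is scalar on $\Lam^1$. Taking brackets of such lifts removes the scalars.
\end{proof}

\begin{proposition}\label{prop_symmetry}
Let $\Omega\subset\MX$ be open, and let $\MY\subset\MV$ be a semialgebraic set containing $\Psi(\Omega)$. Then for every $p$ in a dense open subset of $\Omega$, we have $\gamma\Psi(p)\in\MY$ for all $\gamma\in\Gamma$ close to the identity.
\end{proposition}

\begin{proof}
The set $\MY$ is a finite union of locally closed real analytic submanifolds. Their preimages are locally closed and cover $\Omega$. So every non-empty open subset of $\Omega$ contains a non-empty open set $\Omega'$ that is mapped into one of them. After shrinking $\Omega'$, this submanifold is defined, in an open set containing $\Psi(\Omega')$, by the vanishing of finitely many analytic functions $P$.

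By Lemma \ref{lem_symbol}, all iterated derivatives of $P$ along the fields $M(\zeta,h)$ vanish on $\Psi(\Omega')$. By Lemma \ref{lem_Lie}, so do all iterated derivatives along the Lie algebra of $\Gamma$. For $p\in\Omega'$, the analytic function $\gamma\mapsto P(\gamma\Psi(p))$ thus has zero Taylor series at the identity.
\end{proof}

Semialgebraic sets are closed under projection. We may therefore apply Proposition \ref{prop_symmetry} to relations from which auxiliary unknowns have been eliminated. We will mostly use it in the following two forms.

\begin{corollary}\label{cor_use}
Let $\Omega\subset\MX$ be open.
\begin{itemize}
\item[(i)] Let $t_j:\MV\to V_j$ be equivariant polynomial maps to pairwise non-isomorphic irreducible $\Gamma$-modules, and let $l_j$ be nonzero linear maps from $V_j$ to a common vector space. If $\sum_jl_j(t_j(\Psi))=0$ on $\Omega$, then $t_j(\Psi)=0$ on $\Omega$ for each $j$.
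\item[(ii)] Suppose that a semialgebraic relation not involving $\psi$ holds on $\Omega$. Then, at each point of a dense subset of $\Omega$, it still holds when $\phi$ is replaced by any nearby element of $\Lam^1\otimes\Phi$ and $G,B,F,C,\xi$ are kept fixed.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), the translates of the vector $(t_j(\Psi(p)))_j$ by elements near the identity span the submodule that it generates. This submodule is the sum of those $V_j$ for which $t_j(\Psi(p))\ne0$. By Proposition \ref{prop_symmetry}, for a dense set of $p$ it is annihilated by $\sum_j l_j$, so it is zero. The claim follows by continuity.

For (ii), the group $\SL(\Lam^1)$ acts transitively on $r$-tuples of independent covectors for $r\le3$. So the translates of $\phi$ by elements near the identity fill a neighborhood of $\phi$ in $\Lam^1\otimes\Phi$.
\end{proof}

\section{Vanishing of Excess Obstructions}\label{sec_vanishing}
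In this section, we complete the proof of Theorem \ref{thm_meager}. A relation that holds on an open subset of $\MX$ holds, for each fixed $s$, on an open subset of $X$. It can therefore also be differentiated along $X$. We alternate this operation with the symmetry $\Gamma$.

\subsection{Pointwise Identities}

\begin{proposition}\label{prop_pointwise}
At every point of $\MX$, and for all $\omega_\pm\in\Lam^\pm$, the three vectors
\[
[B(\omega_+),G(\omega_+)],\qquad [C(\omega_-),F(\omega_-)],\qquad [\xi,F(\omega_-)]
\]
are orthogonal to $\Phi$.
\end{proposition}

\begin{proof}
The first two terms of \eqref{eq_stress} together are a nonzero linear function of
\[
t:=\la B\otimes F\ra+\la G\otimes C\ra\in\Lam^+\otimes\Lam^- .
\]
The last term is a nonzero linear function of the symmetric part of $\la\psi\otimes\phi\ra$, which lies in $\Sym^2\Lam^1$. By Corollary \ref{cor_use}(i), $t=0$. Consequently, for every vector field $Y$,
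\begin{equation}\label{eq_current}
\la\iota_YB\we F\ra+\la\iota_YG\we C\ra=0 .
\end{equation}

We take the exterior derivative at a point where $\nabla Y=0$. If $\theta$ is self-dual and $\theta'$ is anti-self-dual, then at that point $d_A\iota_Y\theta=\nabla_Y\theta-\iota_Yd_A\theta$ and $\la\nabla_Y\theta\we\theta'\ra=0$. Hence
\[
d\la\iota_Y\theta\we\theta'\ra=\la d_A\theta'\we\iota_Y\theta\ra-\la d_A\theta\we\iota_Y\theta'\ra .
\]
We apply this to both terms of \eqref{eq_current} and substitute \eqref{eq_Bianchi} and \eqref{eq_adjoint}. The terms containing $\phi$, $B$ and $G$ combine to give
\[
\la[\phi\we G]\we\iota_YB\ra-\la[\phi\we B]\we\iota_YG\ra=-\la\phi\we\iota_Y[B\we G]\ra=-\la\phi(Y),[B\we G]\ra ,
\]
and those containing $\phi$, $C$ and $F$ combine in the same way. The result is
\begin{equation}\label{eq_divergence}
\la\phi(Y),[B\we G]\ra+\la\phi(Y),[C\we F]\ra+\la*[\phi,\xi]\we\iota_YF\ra-\la*\psi\we\iota_YG\ra=0 .
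\end{equation}

The four terms are nonzero linear functions of the tensors
\begin{align*}
\big((Y,\omega_+)\mapsto\la\phi(Y),[B(\omega_+),G(\omega_+)]\ra\big)&\in\Lam^1\otimes\Sym^2\Lam^+,\\
\big((Y,\omega_-)\mapsto\la\phi(Y),[C(\omega_-),F(\omega_-)]\ra\big)&\in\Lam^1\otimes\Sym^2\Lam^-,\\
\la[\phi,\xi]\otimes F\ra&\in\Lam^1\otimes\Lam^-,\\
\la\psi\otimes G\ra&\in\Lam^1\otimes\Lam^+ .
\end{align*}
For the first two terms, the function is the trace over $\Lam^\pm$. These four $\Gamma$-modules are irreducible and pairwise non-isomorphic. By Corollary \ref{cor_use}(i), each of the tensors vanishes, and the first three give the proposition.
\end{proof}

\subsection{The Ranks of the Fields}
Rank is lower semicontinuous, so we can choose a non-empty open set $\Omega\subset\MX$ on which $\phi$, $F$ and $G$ have constant ranks. We fix such a set.

\begin{lemma}\label{lem_nonzero}
On $\Omega$ we have $\rank\phi\ge2$, $F\ne0$ and $G\ne0$.
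\end{lemma}

\begin{proof}
Since $\rank W\ge2$, Lemmas \ref{lem_rankone} and \ref{lem_analytic}(ii) give $\rank\phi\ge2$. Suppose $G=0$ on $\Omega$. Then $[\phi\we F]=0$ by \eqref{eq_Bianchi}. By Corollary \ref{cor_use}(ii) and linearity, at a dense set of points $\alpha\we[e,F]=0$ for all $\alpha\in\Lam^1$ and $e\in\Phi$. So the span of $F$ commutes with $\Phi$. As $\dim\Phi\ge2$, this forces $F=0$ on $\Omega$, contradicting Lemma \ref{lem_analytic}(i). The same argument applies with $F$ and $G$ exchanged.
\end{proof}

\begin{proposition}\label{prop_real}
The solutions in $S$ are not real.
\end{proposition}

\begin{proof}
Suppose they are. Then $\Phi=L$ on $\Omega$. The fields $B$ and $F$ take values in $\ell$, while $G$, $C$ and $\xi$ take values in $L$. The three vectors in Proposition \ref{prop_pointwise} therefore lie in $L$, so they vanish. Each is the cross product of two orthogonal vectors, so
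\[
|B(\omega_+)|\,|G(\omega_+)|=|C(\omega_-)|\,|F(\omega_-)|=|\xi|\,|F(\omega_-)|=0
\]
for all $\omega_\pm$. As $F$ and $G$ are nonzero, $\beta=0$ on $\Omega$. This contradicts Lemma \ref{lem_analytic}(i).
\end{proof}

From now on the solutions in $S$ are full.

\begin{lemma}\label{lem_rankthree}
On $\Omega$ we have $\rank\phi=3$.
\end{lemma}

\begin{proof}
Suppose $\rank\phi=2$. Let $n$ be a local unit normal to $\Phi$, and put $\nu=\nabla_An$. We use superscripts $1,2$ for components in an oriented orthonormal basis of $\Phi$, and we write $\kappa\subset TX$ for the two-dimensional kernel of $\phi$.

We first make an observation. Suppose that, on an open subset of $\Omega$, the self-dual form $\la G,n\ra$ vanishes on $\kappa$. Then it is zero there. Indeed, restriction to a 2-plane is a nonzero functional on $\Lam^+$, while the local orbit of a nonzero vector under $\SL(\Lam^+)$ is open. So the claim follows from Proposition \ref{prop_symmetry} and continuity. For the same reason, if $G$ vanishes on $\kappa$ on an open subset of $\Omega$, then $G=0$ there.

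Applying $d$ and $d^*$ to $\la\phi,n\ra=0$, we get
\[
\la G,n\ra=\phi^1\we\nu^1+\phi^2\we\nu^2,\qquad \la\phi^1,\nu^1\ra+\la\phi^2,\nu^2\ra=0 .
\]
The first equation shows that $\la G,n\ra$ vanishes on $\kappa$, so $\la G,n\ra=0$. By Cartan's lemma, $\nu=\Sigma\phi$ for a symmetric endomorphism $\Sigma$ of $\Phi$. The second equation says that $\Sigma$ is trace-free with respect to the positive definite matrix $\la\phi^a,\phi^b\ra$. Thus $\Sigma$ lies in a two-dimensional space determined by $\phi$, and every nonzero element of that space is invertible.

Next we apply $d$ to $\la G,n\ra=0$ and use \eqref{eq_Bianchi}. This gives
\begin{equation}\label{eq_ranktwo}
\phi^1\we F^2-\phi^2\we F^1=\la G\we\Sigma\phi\ra .
\end{equation}
So the left side lies in a subspace of $\Lam^3$ of dimension at most two that depends only on $\phi$ and $G$. By Proposition \ref{prop_symmetry}, at a dense set of points this remains true when $F$ is moved slightly by $\SL(\Lam^-)$. If $(F^1,F^2)\neq0$, then the span of its translates contains all the pairs $(c_1\omega,c_2\omega)$, $\omega\in\Lam^-$, for some $(c_1,c_2)\ne0$. For these pairs the left side of \eqref{eq_ranktwo} fills the three-dimensional space $(c_2\phi^1-c_1\phi^2)\we\Lam^-$, which is impossible. Hence $F^1=F^2=0$ on $\Omega$.

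It follows that $F_A=F+\frac12[\phi\we\phi]$ takes values in $\R n$. Extending $\Sigma$ by zero on $n$, we obtain
\[
0=[F_A,n]=d_A\nu=\nabla_A\Sigma\we\phi+\Sigma G .
\]
So $\Sigma G$ vanishes on $\kappa$. On the open set where $\Sigma\ne0$, this shows that $G$ vanishes on $\kappa$, and hence $G=0$ by the observation above. By Lemma \ref{lem_nonzero}, that open set is empty. So $n$ is parallel on $\Omega$, and Lemma \ref{lem_analytic}(ii) contradicts fullness.
\end{proof}

\subsection{The Full Case}
We need one elementary fact.

\begin{lemma}\label{lem_proportional}
Let $K,K':\R^3\to\R^3$ be linear maps with $K\ne0$ and $[K'\omega,K\omega]=0$ for all $\omega$. If $\rank K\ge2$, then $K'$ is a multiple of $K$. If $\rank K=1$, then the image of $K'$ is contained in that of $K$.
\end{lemma}

\begin{proof}
For $\omega\notin\ker K$ we have $K'\omega=\lambda(\omega)K\omega$, and such vectors span $\R^3$. This gives the second assertion. If $K\omega_1$ and $K\omega_2$ are independent, then considering $\omega_1+\omega_2$ shows that $\lambda(\omega_1)=\lambda(\omega_2)$. When $\rank K\geq2$, any two vectors outside $\ker K$ can be compared in this way with a third, so $\lambda$ is constant.
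\end{proof}

\begin{proposition}\label{prop_full}
On $\Omega$ we have $\beta=\lambda\beta_0$ for a real function $\lambda$.
\end{proposition}

\begin{proof}
Since $\Phi=\R^3$, the three vectors in Proposition \ref{prop_pointwise} vanish. So Lemma \ref{lem_proportional} applies to the pairs $(G,B)$ and $(F,C)$. Moreover, $\xi=0$ if $\rank F\ge2$, and $\xi$ lies in the span of $F$ if $\rank F=1$. As $\beta_0\neq0$, the conclusion is a closed condition, and it suffices to prove it on a dense subset of $\Omega$.

\textbf{Case 1: $\rank F\ge2$.}
Here $\xi=0$ and $C=-\lambda F$ for a function $\lambda$. The second equation of \eqref{eq_adjoint}, combined with \eqref{eq_Bianchi}, becomes
\[
[\phi\we K]=d\lambda\we F,\qquad K:=B-\lambda G .
\]
So $[\phi\we K]$ lies in the four-dimensional space $\Lam^1\we F$. By Corollary \ref{cor_use}(ii) and linearity, at a dense set of points $[\phi'\we K]$ lies in this space for every $\phi'\in\Lam^1\otimes\R^3$.

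If $K\ne0$, choose an oriented orthonormal basis of $\R^3$ with $K^3\ne0$. When $\phi'^3=0$, the first two components of $[\phi'\we K]$ are $\phi'^2\we K^3$ and $-\phi'^1\we K^3$. So the map $\phi'\mapsto[\phi'\we K]$ has rank at least eight, which is a contradiction. Thus $B=\lambda G$.

\textbf{Case 2: $\rank F=1$ and $\rank G\ge2$.}
Let $w$ be a unit vector spanning $F$. We have $B=\lambda G$, $C+\lambda F=c\otimes w$ and $\xi=\tau w$, with $c\in\Lam^-$ and $\tau\in\R$. The first equation of \eqref{eq_adjoint}, combined with \eqref{eq_Bianchi}, becomes
\[
c\we[\phi,w]+\tau*[\phi,w]=d\lambda\we G .
\]
As in Case 1, at a dense set of points the left side lies in the four-dimensional space $\Lam^1\we G$ for every choice of $\phi$. As $\phi$ varies, $[\phi,w]$ fills the eight-dimensional space $\Lam^1\otimes w^\perp$. The operator $\hat c+\tau$ is invertible unless $c=0$ and $\tau=0$. Hence $C=-\lambda F$ and $\xi=0$.

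\textbf{Case 3: $\rank F=\rank G=1$.}
For local unit sections $w$ and $z$ of $E$, we can write
\[
F=f\otimes w,\quad C=c\otimes w,\quad \xi=\tau w,\qquad G=q\otimes z,\quad B=b\otimes z,
\]
with $f\ne0$ and $q\neq0$. For $e\perp z$, put $\nu=\la\nabla_Az,e\ra$ and $\alpha=\la[\phi,w],e\ra$. The $e$-components of the equations for $d_AG$ and $d_AB$ are
\[
\hat q\,\nu=-\hat f\alpha,\qquad \hat b\,\nu=(\hat c+\tau)\alpha .
\]
Eliminating $\nu$, we obtain the algebraic relation
\begin{equation}\label{eq_quaternion}
\hat b\,\hat q^{-1}\hat f\,\alpha=-(\hat c+\tau)\alpha\qquad\text{for all } e\perp z .
\end{equation}
By Corollary \ref{cor_use}(ii) and linearity, at a dense set of points this holds for every choice of $\phi$. If we take $e$ not parallel to $w$, then $\alpha$ is arbitrary. Therefore
\[
\hat b\,\hat q^{-1}=-(\hat c+\tau)\hat f^{-1}.
\]
The left side is a left multiplication by a quaternion, and the right side is a right multiplication. So both equal a real number $\lambda$. This means that $b=\lambda q$, $c=-\lambda f$ and $\tau=0$.
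\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_meager}]
If the theorem fails, Section \ref{subsec_S} provides the set $S$. Its solutions are full by Proposition \ref{prop_real}. By Proposition \ref{prop_full}, there are $s\in S$ and a non-empty connected open set $U\subset X$ on which $G\ne0$ and $\beta=\lambda\beta_0$, with $\lambda$ smooth. Both $\beta$ and $\beta_0$ satisfy \eqref{eq_adjoint}, so $d\lambda\we G=0$, and $\lambda$ is constant on $U$. By Lemma \ref{lem_analytic}(i), $\beta=\lambda\beta_0$ on all of $X$. This contradicts the choice of $\beta$ as an excess obstruction.
\end{proof}

\section{The Moduli Space for a Generic Metric}
In this section, we pass from analytic to smooth metrics and prove Theorem \ref{thm_main}.

\begin{proposition}\label{prop_residual}
The smooth metrics for which no solution has an excess obstruction form a dense $G_\delta$ set in the $C^\infty$ topology.
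\end{proposition}

\begin{proof}
By Theorem \ref{thm_meager} and the Baire category theorem, such metrics are dense in $\MP$, and hence dense among all smooth metrics. It remains to show that the complement is a countable union of closed sets.

Fix $E$ and $A_0$, and in the real case a splitting, as in Section \ref{subsec_S}. Let $\mathcal N$ be the metrizable space of smooth triples $(g,A,\phi)$ satisfying \eqref{eq_KW} and \eqref{eq_slice}. By elliptic estimates, for each integer $j$ the closed subset of $\mathcal N$ where $\|A-A_0\|_{C^2}+\|\phi\|_{C^2}\le j$ maps properly to the space of metrics.

The rank of $W$ is lower semicontinuous, since a sequence of parallel orthogonal projections has a convergent subsequence. The dimensions of $H^2$ and $H^2_\R$ are upper semicontinuous. So the triples that admit an excess obstruction form the intersection of an open set with a closed set, which is a countable union of closed sets. By properness, so is its image in the space of metrics.
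\end{proof}

The abelian solutions are handled by the classical argument for reducible instantons; cf.\ \cite{FU} and \cite[Section 4.3]{DK}.

\begin{proposition}\label{prop_abelian}
If $\chi+\sigma>0$, then for a residual set of metrics there is no abelian solution on any bundle with $p_1(E)<0$.
\end{proposition}

\begin{proof}
For an abelian solution, $W$ is a flat Euclidean line bundle and $[\phi\we\phi]=0$. The form $G=d\phi\in\Omega^2(W)$ is exact and self-dual, so it vanishes. Thus $\phi$ is a nonzero harmonic form and $b^1(X;W)\ge1$. Since
\[
b^0(X;W)-b^1(X;W)+b^+(X;W)=\tfrac12(\chi+\sigma)>0,
\]
we get $b^+(X;W)>0$. On the other hand, $F=F_A\in\Omega^2(W)$ is a nonzero anti-self-dual harmonic form. Up to a constant factor, it represents the twisted Euler class of $W^\perp$, so its class belongs to a countable set.

Fix $W$ with $b^+(X;W)>0$ and a nonzero class in $H^2(X;W)$. The metrics for which the harmonic representative $f$ of this class is anti-self-dual form a closed set. Suppose this set has an interior point, and let $b\neq0$ be a self-dual harmonic form with values in $W$ for that metric. Differentiating $f+*f=0$ in a direction $h$ and pairing with $b$ gives $\int_X\la b,h\cdot f\ra=0$, because $\dot f$ is exact. As $h$ is arbitrary, $b\otimes f=0$. This contradicts unique continuation for harmonic forms.
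\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\MR$ be the set in Proposition \ref{prop_residual}, intersected with the set in Proposition \ref{prop_abelian} when $\chi+\sigma>0$. Then (iii) holds.

A gauge transformation that fixes $(A,\phi)$ acts trivially on $W$. So full and real solutions have trivial stabilizer. For real solutions, $H^2_\R=0$, and (ii) follows from the implicit function theorem and \eqref{eq_index}.

Let $(A,\phi)$ be full, so that $H^2=\R\beta_0$ with $\beta_0\ne0$. For an arbitrary pair, put $\tilde\beta_0=(G^+,-F^-,0)$. By \eqref{eq_CW},
\begin{equation}\label{eq_redundant}
\la\ME,\tilde\beta_0\ra_{L^2}=\int_X\la F\we G\ra=0 .
\end{equation}
Let $\Pi$ be the $L^2$-orthogonal projection onto the complement of $\beta_0$. If a pair near $(A,\phi)$ has $\Pi\ME=0$, then $\ME=c\beta_0$ for some $c\in\R$. Since $\la\beta_0,\tilde\beta_0\ra_{L^2}\ne0$ for such a pair, \eqref{eq_redundant} gives $c=0$. Hence $\ME$ and $\Pi\ME$ have the same zeros near $(A,\phi)$. On a slice for the gauge group, $\Pi\ME$ is a submersion, and its index is $1-3\chi$ by \eqref{eq_index}. Fullness is an open condition, so this proves (i).
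\end{proof}

\section{Applications}
In this section, we deduce the remaining statements of the introduction.

\subsection{Compactness for Generic Metrics}

\begin{proof}[Proof of Theorem \ref{thm_vanishing}]
The hypothesis gives $\chi\ge1$, $\chi+\sigma>0$ and $3\chi-\sigma\ge0$. If $p_1(E)<0$, then both dimensions in Theorem \ref{thm_main} are negative and there are no abelian solutions. So every solution on $E$ is an instanton. If $p_1(E)\ge0$, then every solution is flat by Lemma \ref{lem_identities}.

Now suppose that every homomorphism $\pi_1(X)\to\PSL_2(\C)$ has finite image. Then $b_1(X)=0$, so $\chi\ge2+|\sigma|$ and the first part applies. A flat solution corresponds to an equivariant harmonic map from the universal cover of $X$ to hyperbolic three-space, whose differential is identified with $\phi$ \cite{Corlette}. The holonomy is finite, so this map descends to a compact cover of $X$. It is therefore constant, and $\phi=0$.
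\end{proof}

\subsection{The Deformation Problem}

\begin{proof}[Proof of Theorem \ref{thm_deformation}]
By Theorem \ref{thm_vanishing}, every solution with $\phi\ne0$ is flat. So in any sequence of solutions with $\|\phi_i\|_{L^2}\to\infty$, all but finitely many terms are flat. The converse is immediate.
\end{proof}

For the examples we use harmonic maps to trees, as in \cite{HWZ}. We recall the two results that we need. Let $\pi_1(X)$ act on a locally finite simplicial tree, with no fixed point and no fixed end.
\begin{itemize}
\item[(a)] There is a Lipschitz equivariant energy minimizing map $u$ from the universal cover of $X$ to the tree \cite[Section 2.1]{KS}.
\item[(b)] Away from a closed singular set of Hausdorff codimension at least two, $u$ is locally a harmonic function with values in a geodesic. On each compact subdomain there are Lipschitz functions $0\le\eta_j\le1$ that vanish near the singular set, tend to $1$ off it, and satisfy $\int|\nabla\nabla u|\,|\nabla\eta_j|\to0$ \cite[Theorem 6.4]{GS}.
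\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor_example}]
The group $A_6*A_6$ acts on its Bass--Serre tree, which is locally finite, with no fixed point and no fixed end. Given a metric on $X$, let $u$ be as in (a). It is not constant, because there is no fixed point. By (b), $\bv=\pm du$ descends to a bounded two-valued harmonic 1-form on $X$, which is nowhere zero off a proper closed subset. On the regular set we have the Bochner formula
\[
\tfrac12d^*d|\bv|^2+|\nabla\bv|^2+\mathrm{Ric}(\bv,\bv)=0 .
\]
Multiply it by $\rho^2\eta_j$, where $\rho$ is a fixed local cutoff function, and integrate by parts. The term containing $\nabla\eta_j$ tends to zero by (b), and the term containing $\nabla\rho$ is absorbed using the Cauchy--Schwarz inequality. So $\int\rho^2\eta_j|\nabla\bv|^2$ is bounded, and $\nabla\bv\in L^2$ by Fatou's lemma. Thus $\bv$ is a $\ZT$ harmonic 1-form.

The group $A_6$ is simple, and it is not among the finite subgroups of $\PSL_2(\C)$. Hence every homomorphism $A_6*A_6\to\PSL_2(\C)$ is trivial. By Theorem \ref{thm_vanishing}, for $g\in\MR$ every solution has $\phi=0$. So no $\ZT$ harmonic 1-form is a limit of solutions.
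\end{proof}

\end{document}
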